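\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{exam}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\id}{\mathrm{id}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\UCPT}{\mathrm{UCPT}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\MU}{\mathcal{MU}}
\newcommand{\FM}{\mathcal{FM}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lecp}{\leq_{\mathrm{cp}}}

\begin{document}
\title[The asymptotic quantum Birkhoff problem]{Sharp results on the asymptotic quantum Birkhoff problem and the noncommutative little Grothendieck inequality}
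\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the approximation of tensor powers of a unital quantum channel by mixtures of unitary channels. Haagerup and Musat showed that such an approximation is impossible for non-factorizable channels. We prove that if a channel is an interior point of the set of channels which factorize through an ultrapower of the hyperfinite II$_1$ factor, then all its large tensor powers are exactly mixed unitary. This characterizes the asymptotic quantum Birkhoff property away from the boundary of a convex body, and it implies that the property is undecidable. We also find the optimal universal bound on the asymptotic cb-distance to the mixed unitary channels. It is $1$ in general, and $2-128/(9\pi^2)$ for channels of full Kraus rank. The latter number is also the supremum of the distance from a unital channel to the factorizable ones. As an application of the methods, we show that the best constant in the noncommutative little Grothendieck inequality for maps into $OH$ is $3\pi/8$.
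\end{abstract}

\maketitle

\section{Introduction}

Birkhoff's theorem on doubly stochastic matrices has no literal counterpart on $M_n=M_n(\C)$. For $n\geq 3$, there are unital, completely positive, trace-preserving maps on $M_n$ which are not averages of automorphisms (see \cite{LS}). Their work on environment-assisted communication led J.~A.~Smolin, F.~Verstraete and A.~Winter \cite{SVW} to suggest that the theorem might be recovered for large tensor powers. This became known as the asymptotic quantum Birkhoff conjecture \cite{We}. We call the maps in question \emph{channels}, and write $\UCPT(n)$ for the set of channels on $M_n$.

\begin{defi}
Let $\MU(n)=\mathrm{conv}(\mathrm{Aut}(M_n))$ be the set of \emph{mixed unitary} channels. The \emph{Birkhoff defect} of $T\in\UCPT(n)$ is
\[ \delta(T)=d_{\cb}(T,\MU(n)). \]
The channel $T$ has the \emph{asymptotic quantum Birkhoff property} (AQBP) if $\delta(T^{\otimes k})\to 0$ as $k\to\infty$.
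\end{defi}

U.~Haagerup and M.~Musat \cite{HM11} refuted the conjecture by means of the factorizable maps of C.~Anantharaman-Delaroche \cite{AD}. By \cite[Theorem 2.2]{HM11}, these may be defined on $M_n$ as follows.

\begin{defi}
Given a von Neumann algebra $N$ with a normal faithful tracial state $\tau_N$ and a unitary $u\in M_n\otimes N$, put
\[ \Phi_u(x)=(\id\otimes\tau_N)(u^*(x\otimes 1)u),\qquad x\in M_n. \]
The maps $\Phi_u$ are the \emph{factorizable} channels, and they form the set $\FM(n)$. We write $\F_m(n)$ for the convex hull of the maps $\Phi_u$ with $N=M_m$, and $\F(n)$ for the closure of $\bigcup_m\F_m(n)$.
\end{defi}

\begin{rem}\label{rem:sets}
All these sets are compact and convex, and
\[ \MU(n)=\F_1(n)\subseteq\F_m(n)\subseteq\F_{mm'}(n)\subseteq\F(n)\subseteq\FM(n). \]
By \cite[Theorem 3.6]{HM15}, $\F(n)$ consists of the maps $\Phi_u$ with $N=R^\omega$, an ultrapower of the hyperfinite II$_1$ factor. By \cite[Theorem 3.7]{HM15} and the negative solution of Connes' embedding problem \cite{JNVWY}, $\F(n)\neq\FM(n)$ for some $n$.
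\end{rem}

The proof of \cite[Theorem 6.1]{HM11} shows that $\delta(T^{\otimes k})\geq d_{\cb}(T,\FM(n))$, and non-factorizable channels exist for every $n\geq 3$. Further lower bounds were given by N.~Yu, R.~Duan and Q.~Xu \cite{YDX}. Some factorizable Schur multipliers also fail the AQBP \cite{HM15,YDX}. In the positive direction, C.~Mendl and M.~Wolf \cite{MW} found channels $T\notin\MU(3)$ with $T\otimes T\in\MU(9)$, and their examples were extended in \cite{HM15}. These results leave two questions open: which channels have the AQBP, and by how much can it fail?

Section 2 contains general facts about the sets $\F_m(n)$. The main observation is that one completely depolarized subsystem can serve as the ancilla for any number of channels.

In Section 3 we address the first question. We prove (Theorem \ref{th:aqbp}) that
\[ T\in\mathrm{int}\,\F(n)\ \Longrightarrow\ \delta(T^{\otimes k})=0\ \text{ for all large }k, \]
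whereas every channel outside $\F(n)$ fails the AQBP. Thus, for almost every channel, the AQBP is equivalent to factorizability through $R^\omega$. On the boundary of $\F(n)$, we prove the AQBP for all channels of full Kraus rank which factorize through a finite-dimensional algebra. This settles the Mendl--Wolf family completely (Example \ref{ex:MW}). We also deduce that no algorithm decides the AQBP, or whether some tensor power of a channel is mixed unitary (Theorem \ref{th:undec}). The decidability of the latter problem was raised by M.~Wolf, T.~Cubitt and D.~P\'erez-Garc\'{\i}a \cite[Section 3.4]{WCP}.

Section 4 provides two estimates for circular sums with operator coefficients. Both involve the constant
\[ \kappa=\frac{8}{3\pi}, \]
which is the $L^1$-norm of a circular element. This constant occurs in the analysis of polar rounding of Gaussian matrices by A.~Bandeira, C.~Kennedy and A.~Singer \cite{BKS}. Recently J.~Wan and J.~Wu \cite{WW} showed that $\kappa^{-2}$ is the optimal Grothendieck constant for positive bimodule operators over irreducible inclusions of finite factors. Their setting is tracial. We need an estimate in operator norm which is uniform in the coefficient algebra, and an $L^1$-estimate with non-tracial weights.

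In Section 5 we answer the second question (Theorem \ref{th:defect}). With suprema taken over channels in all dimensions,
\begin{align*}
\sup_T\ \limsup_{k\to\infty}\delta(T^{\otimes k})&=1,\\
\sup_{T\text{ of full Kraus rank}}\ \limsup_{k\to\infty}\delta(T^{\otimes k})&=\sup_T\, d_{\cb}(T,\FM(n))=2-\frac{128}{9\pi^2}=0.5589\ldots
\end{align*}

Finally, Section 6 concerns the best constant $C_0$ in the little Grothendieck inequality of G.~Pisier and D.~Shlyakhtenko \cite{PS} for completely bounded maps into $OH$. It was shown in \cite{HM08} that $C_0\leq\sqrt2$, and in \cite[Section 7]{HM11} that $C_0>1$; the latter paper asks for its value. We prove that $C_0=3\pi/8$ (Theorem \ref{th:GT}).

We do not decide the AQBP for every boundary point of $\F(n)$, and we do not compute the asymptotic defect of an individual non-factorizable channel. See Remarks \ref{rem:boundary} and \ref{rem:open}.

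\section{Factorizations through matrix algebras}

Let $\tau_n$ be the normalized trace on $M_n$, and let $S_n(x)=\tau_n(x)1$ be the completely depolarizing channel. We write $\Psi\lecp\Phi$ if $\Phi-\Psi$ is completely positive. A channel $T$ has \emph{full Kraus rank} if its Choi matrix is invertible, that is, if $cS_n\lecp T$ for some $0<c<1$. Interiors and boundaries refer to the real affine space $\Aff(n)$ of unital, trace-preserving, $*$-preserving linear maps on $M_n$, where $n\geq2$. We permute tensor factors without comment.

In the next lemma, (a) is \cite[Proposition 3.4]{HM15} and (d) is the argument of \cite[Theorem 6.1]{HM11}. The reuse of an ancilla in (b) is in the spirit of catalytic randomness \cite{BWGE}.

\begin{lemma}\label{lem:basic}
Let $T\in\UCPT(n)$.
\begin{enumerate}
\item[(a)] $T\in\F_m(n)$ if and only if $T\otimes S_m\in\MU(nm)$.
\item[(b)] If $T\in\F_m(n)$ and $T'\in\F_m(n')$, then $T\otimes T'\in\F_m(nn')$.
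\item[(c)] If $T\in\F_m(n)$, then $d_{\cb}(T,\F_{m'}(n))\leq 2m/m'$ for all $m'\geq1$.
\item[(d)] $\delta(T^{\otimes k})\geq d_{\cb}(T,\F(n))$ for all $k\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a unitary $u\in M_n\otimes M_m$ we have
\[ \Phi_u\otimes S_m=(\id\otimes S_m)\circ\mathrm{ad}(u^*)\circ(\id\otimes S_m), \]
and $S_m$ is mixed unitary. Conversely, the complete contraction $\Psi\mapsto(\id\otimes\tau_m)\Psi(\,\cdot\otimes1)$ maps $\MU(nm)$ into $\F_m(n)$, and it sends $T\otimes T'$ to $T$ for every $T'\in\UCPT(m)$. This proves (a) and (d). Part (b) follows from (a) and the identity
\[ T\otimes T'\otimes S_m=(T\otimes\id\otimes S_m)\circ(\id\otimes T'\otimes S_m). \]
For (c), write $m'=qm+r$ with $0\leq r<m$. A unitary $u\in M_n\otimes M_m$ gives the unitary $u'=u^{\oplus q}\oplus1\in M_n\otimes M_{m'}$, and $\Phi_{u'}=(1-r/m')\Phi_u+(r/m')\id$.
\end{proof}

For $m=1$, the following lemma says that $S_n$ is an interior point of $\MU(n)$, a result of J.~Watrous \cite{Wa}.

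\begin{lemma}\label{lem:ball}
Let $m\geq1$, $n\geq2$, and let $\mathcal C$ be the convex hull of the maps $\alpha\circ(S_m\otimes\id_n)\circ\beta$ with $\alpha,\beta\in\mathrm{Aut}(M_{mn})$. Then $S_{mn}$ is an interior point of $\mathcal C$. Moreover, $C\otimes\Psi$ is mixed unitary whenever $C\in\mathcal C$ and $\Psi\in\F_m(n')$.
\end{lemma}

\begin{proof}
The last claim follows from Lemma \ref{lem:basic}(a). Let $V$ be the space of traceless self-adjoint matrices in $M_{mn}$. Restriction to $V$ identifies $\Aff(mn)$ with $\mathrm{End}_{\mathbb R}(V)$ and sends $S_{mn}$ to $0$. The automorphisms act irreducibly on the complexification of $V$, so they span $\mathrm{End}_{\mathbb R}(V)$. Hence the maps $\alpha\circ(S_m\otimes\id_n)\circ\beta$ span a nonzero two-sided ideal, which must be all of $\mathrm{End}_{\mathbb R}(V)$. Their Haar average is $0$. A linear functional which is nonnegative on all of them therefore vanishes on all of them, and so is zero. Thus $0$ is an interior point of their convex hull.
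\end{proof}

We next add a little depolarizing noise to a channel. The point is that noise of size $\eps$, with $1/k\ll\eps\ll1/\sqrt k$, produces many depolarized tensor factors while barely changing the $k$-th tensor power.

\begin{lemma}\label{lem:noise}
Let $T\in\UCPT(n)$, $0<\eps<1$, and $T_\eps=(1-\eps)T+\eps S_n$.
\begin{enumerate}
\item[(a)] For all $k,m\geq1$,
\[ \delta(T_\eps^{\otimes k})\leq\max_{1\leq j\leq k}d_{\cb}(T^{\otimes j},\F_m(n^j))+2m\,n^{-k\eps/2}+\frac{8}{k\eps}. \]
\item[(b)] If $cS_n\lecp T$ with $0<c<1$, then $\|T^{\otimes k}-T_\eps^{\otimes k}\|_{\cb}\leq(e^{k\eps^2/c}-1)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $J\subseteq\{1,\ldots,k\}$ put $w_\eps(J)=\eps^{|J|}(1-\eps)^{k-|J|}$. Then
\[ T_\eps^{\otimes k}=\sum_Jw_\eps(J)\,S_n^{\otimes J}\otimes T^{\otimes J^c}. \]
By Chebyshev's inequality, the sets with $|J|<k\eps/2$ have total weight at most $4/(k\eps)$, and a defect is never larger than $2$. For the other sets, $S_n^{\otimes J}=S_{m'}$ with $m'\geq n^{k\eps/2}$. Now (a) follows from Lemma \ref{lem:basic}(a),(c) and the convexity of $\delta$.

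For (b), write $T=(1-c)T'+cS_n$ with $T'$ a channel. Then $T_\eps=(1-c')T'+c'S_n$, where $c'=c+\eps(1-c)$. Expanding both tensor powers as above and using the Cauchy--Schwarz inequality, we get
\begin{align*}
\|T^{\otimes k}-T_\eps^{\otimes k}\|_{\cb}^2&\leq\Big(\sum_J|w_{c'}(J)-w_c(J)|\Big)^2\leq\sum_J\frac{w_{c'}(J)^2}{w_c(J)}-1\\
&=\Big(1+\frac{\eps^2(1-c)}{c}\Big)^k-1.\qedhere
\end{align*}
\end{proof}

\section{On the asymptotic quantum Birkhoff property}

\begin{theorem}\label{th:aqbp}
Let $T\in\UCPT(n)$, $n\geq2$.
\begin{enumerate}
\item[(1)] If $T$ is an interior point of $\F(n)$, then $T^{\otimes k}$ is mixed unitary for all sufficiently large $k$.
\item[(2)] If $T$ has full Kraus rank and $d_{\cb}(T,\F_m(n))=o(1/\log m)$ as $m\to\infty$, then $T$ has the AQBP. This applies to every channel of full Kraus rank which factorizes through a finite-dimensional algebra $N$.
\end{enumerate}
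\end{theorem}

\begin{proof}
(1) Write $T=(1-\eps)T_0+\eps S_n$, where $0<\eps<1$ and $T_0$ is still an interior point of $\F(n)$. The sets $\F_{n^a}(n)$ increase with $a$. Their union is convex, and it is dense in $\F(n)$ by Lemma \ref{lem:basic}(c), so it contains the interior of $\F(n)$. Fix $m=n^a$ with $T_0\in\F_m(n)$. Then $T\in\F_m(n)$ as well.

The channel $\Theta=T^{\otimes(a+1)}$ acts on $M_m\otimes M_n$. By Lemma \ref{lem:basic}(b),
\[ \Theta=pS_{mn}+(1-p)\Theta_0,\qquad p=\eps^{a+1},\quad\Theta_0\in\F_m(mn). \]
Let $\mathcal C$ be as in Lemma \ref{lem:ball}. Since $S_{mn}$ is interior to $\mathcal C$, there is an integer $r$ for which
\[ D=pS_{mn}+\frac{1-p}{r}\,\Theta_0 \]
is a positive multiple of an element of $\mathcal C$. In the expansion of $\Theta^{\otimes r}$, only the term $\Theta_0^{\otimes r}$ has no factor $S_{mn}$. Sharing this term equally among the $r$ terms with exactly one such factor gives
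\begin{align*}
\Theta^{\otimes r}={}&(1-p)^{r-1}\sum_{j=1}^r\Theta_0^{\otimes(j-1)}\otimes D\otimes\Theta_0^{\otimes(r-j)}\\
&+\sum_{|J|\geq2}p^{|J|}(1-p)^{r-|J|}\,S_{mn}^{\otimes J}\otimes\Theta_0^{\otimes J^c}.
\end{align*}
By Lemma \ref{lem:basic}(b), every summand is a positive multiple of a channel $C\otimes\Psi$ with $C\in\mathcal C$ and $\Psi\in\F_m((mn)^{r-1})$. This form is preserved on tensoring with further copies of $T$. By Lemma \ref{lem:ball}, $T^{\otimes k}$ is mixed unitary for all $k\geq r(a+1)$.

(2) Let $cS_n\lecp T$, and fix $\theta>0$. For large $k$, put $\eps=\theta/\sqrt k$ and $m=\lfloor n^{k\eps/4}\rfloor$. By hypothesis there is $\Psi\in\F_m(n)$ with $\|T-\Psi\|_{\cb}=o(\eps)$ as $k\to\infty$. Since $S_n$ is interior to $\MU(n)$, the map
\[ \Psi'=S_n+\eps^{-1}(1-2\eps)(T-\Psi) \]
is mixed unitary for large $k$. Hence
\[ T_{2\eps}=(1-2\eps)\Psi+\eps\Psi'+\eps S_n=(1-\eps)T'+\eps S_n,\qquad T'\in\F_m(n). \]
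Lemmas \ref{lem:basic}(b) and \ref{lem:noise}(a), applied to $T'$, give
\[ \delta(T_{2\eps}^{\otimes k})\leq2n^{-k\eps/4}+\frac8{k\eps}\longrightarrow0. \]
By Lemma \ref{lem:noise}(b), $\limsup_k\delta(T^{\otimes k})\leq(e^{4\theta^2/c}-1)^{1/2}$. Now let $\theta\to0$.

Finally, if $T=\Phi_u$ with $N=\bigoplus_iM_{m_i}$, then $T\in\F_{m_0}(n)$ for $m_0=\prod_im_i$. Lemma \ref{lem:basic}(c) gives $d_{\cb}(T,\F_m(n))=O(1/m)$.
\end{proof}

Together with Lemma \ref{lem:basic}(d), this yields the following characterization.

\begin{cor}\label{cor:char}
If $T\in\UCPT(n)$ is not on the boundary of the convex body $\F(n)$, then the following are equivalent:
\begin{enumerate}
\item[(i)] $T$ has the AQBP.
\item[(ii)] Some tensor power of $T$ is mixed unitary.
\item[(iii)] All sufficiently large tensor powers of $T$ are mixed unitary.
\item[(iv)] $T=\Phi_u$ for a unitary $u\in M_n\otimes R^\omega$.
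\end{enumerate}
In particular, the equivalence holds on a dense open subset of $\UCPT(n)$ of full Lebesgue measure.
\end{cor}

\begin{exam}\label{ex:MW}
Let $W^\pm(x)=(\Tr(x)1\pm x^t)/(3\pm1)$ on $M_3$. The Mendl--Wolf family is $T_\lambda=\lambda W^++(1-\lambda)W^-$, $0\leq\lambda\leq1$. It is known that $T_\lambda$ is mixed unitary exactly when $\lambda\geq1/3$ \cite{MW}, that it is factorizable exactly when $\lambda\geq2/27$ \cite[Section 5]{HM15}, and that it has the AQBP when $\lambda\geq1/4$ \cite[Theorem 6.1]{HM15}.

We recall why $T_{2/27}\in\F_3(3)$. Let $s\in M_3\otimes M_3$ be the flip, and let $q$ be the projection onto $\sum_ie_i\otimes e_i$. Then $u=s-2q$ is unitary, with partial transpose $u'=3q-\frac23s$. By Schur's lemma, the average of $\Phi_{(w\otimes1)u(w^t\otimes1)}$ over unitaries $w\in M_3$ is $T_\lambda$, where $\lambda=\frac12(1+\tau_9(u^*u'))=\frac2{27}$.

The channel $T_{2/27}$ has full Kraus rank. Since $T_{2/3}=S_3$ is interior to $\F(3)$, so is $T_\lambda$ for $2/27<\lambda<1$. Theorem \ref{th:aqbp} now shows that \emph{$T_\lambda$ has the AQBP if and only if $\lambda\geq2/27$}, and that for $\lambda>2/27$ all its large tensor powers are mixed unitary.
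\end{exam}

\begin{rem}\label{rem:boundary}
Both behaviours occur on the boundary. The channel $T_{2/27}$ has the AQBP. The Schur multiplier of \cite[Example 3.3]{HM11} factorizes through a matrix algebra, but fails the AQBP \cite[Section 2]{HM15}. So the rank condition in Theorem \ref{th:aqbp}(2) cannot be dropped. We do not know whether the rate condition there can be replaced by the assumption $T\in\F(n)$.
\end{rem}

Condition (iv) of Corollary \ref{cor:char} cannot be replaced by an effective criterion.

\begin{theorem}\label{th:undec}
There is no algorithm which, given $n$ and a channel $T\in\UCPT(n)$ with matrix entries in $\mathbb Q(i)$, decides whether $T$ has the AQBP. The same holds for each of the properties \textup{(ii)} and \textup{(iii)} in Corollary \ref{cor:char}.
\end{theorem}

\begin{proof}
We use the main theorem of \cite{JNVWY} in its synchronous form, as is done in \cite{GH}. It computes from a Turing machine finite sets $X$, $A$ and $L\subseteq(X\times A)^2$, the last of which lists the losing answers of a game, with the following property. Consider projections $p_{x,a}$ in a tracial von Neumann algebra such that
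\begin{equation}\label{eq:game}
\sum_{a\in A}p_{x,a}=1\ \ (x\in X),\qquad\tau(p_{x,a}p_{y,b})=0\ \ \big(((x,a),(y,b))\in L\big).
\end{equation}
If the machine halts, then \eqref{eq:game} has a solution in a matrix algebra. Otherwise it has no solution in $R^\omega$.

Let $n=1+2|X||A|$. Consider unit vectors $\xi_0$ and $\xi_{x,a,s}$, $s\in\{-1,i\}$, in a Hilbert space, for which there are vectors $\eta_{x,a}$ satisfying
\[ \xi_{x,a,s}=\xi_0+(s-1)\eta_{x,a},\qquad\sum_a\eta_{x,a}=\xi_0,\qquad\eta_{x,a}\perp\eta_{y,b}\ \text{ on }L. \]
The Schur multipliers given by the Gram matrices of such families form a compact set $\mathcal K\subseteq\UCPT(n)$, which is semialgebraic over $\mathbb Q$.

We claim that $\mathcal K$ meets $\F(n)$ if and only if the machine halts. A matrix solution of \eqref{eq:game} gives unitaries $u_0=1$ and $u_{x,a,s}=1+(s-1)p_{x,a}$, and their direct sum $u$ satisfies $\Phi_u\in\mathcal K\cap\F(n)$. Conversely, an element of $\mathcal K\cap\F(n)$ equals $\Phi_u$ for a unitary $u\in M_n\otimes R^\omega$. As $\Phi_u$ is a Schur multiplier, $u$ is diagonal, and its diagonal entries have the prescribed Gram matrix in $L^2(R^\omega)$ (see \cite[Section 2]{HM11}). We may assume that $u_0=1$. Then $u_{x,a,s}=1+(s-1)p_{x,a}$ for some $p_{x,a}\in R^\omega$. Each $p_{x,a}$ is normal, with spectrum in $\{z:|1-2z|=|1+(i-1)z|=1\}=\{0,1\}$. So these are projections, and they satisfy \eqref{eq:game}.

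Each of the three properties defines a set $\mathcal P$ with $\mathrm{int}\,\F(n)\subseteq\mathcal P\subseteq\F(n)$. Suppose that it is decidable. Then we can enumerate the rational points $Z$ of $\Aff(n)\setminus\mathcal P$. Since $\MU(n)$ is semialgebraic, Tarski's decision procedure finds an open rational Euclidean ball $O\subseteq\MU(n)$ around $S_n$. For each $Z$ in the list, consider the open cone
\[ O_Z=\{Z+t(Z-Z'):t>0,\ Z'\in O\}. \]
It misses $\F(n)$, since otherwise $Z$ would be interior to $\F(n)$. These cones cover $\Aff(n)\setminus\F(n)$. Indeed, if $Y\notin\F(n)$ and $t$ is small, then the open set $(Y+tO)/(1+t)$ misses $\F(n)$. It contains a rational point $Z$, and $Y\in O_Z$.

By compactness, the machine fails to halt if and only if finitely many of the cones cover $\mathcal K$. Any such covering can be verified by Tarski's procedure. The non-halting machines would thus be recursively enumerable, a contradiction.
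\end{proof}

\section{Two estimates for circular sums}

Let $\Gamma_1,\Gamma_2,\ldots$ be independent random $m\times m$ matrices whose entries are independent centered complex Gaussians of variance $1/m$. For a unital C$^*$-algebra $\mathcal B$ and a square-integrable random element $V$ of $\mathcal B\otimes M_m$, put
\[ \E_m(V)=\E(\id\otimes\tau_m)(V),\qquad\widehat V_\alpha=\E_m(V(1\otimes\Gamma_\alpha^*)). \]
With $W=V-\sum_{\alpha\leq r}\widehat V_\alpha\otimes\Gamma_\alpha$, the orthonormality of the $\Gamma_\alpha$ gives
\begin{equation}\label{eq:bessel}
\E_m(V^*(x\otimes1)V)=\sum_{\alpha\leq r}\widehat V_\alpha^*x\widehat V_\alpha+\E_m(W^*(x\otimes1)W),\qquad x\in\mathcal B.
\end{equation}
For a tuple $b=(b_\alpha)_{\alpha\leq r}$ we write $\|b\|_c=\|\sum_\alpha b_\alpha^*b_\alpha\|^{1/2}$.

\begin{prop}\label{prop:round}
For every $\eps>0$ there is $m_0$ with the following property. Let $m\geq m_0$, let $\mathcal B$ be any unital C$^*$-algebra, and let $b_1,\ldots,b_r\in\mathcal B$ satisfy $\sum b_\alpha^*b_\alpha\leq1$ and $\sum b_\alpha b_\alpha^*\leq1$. Then there is a random contraction $U\in\mathcal B\otimes M_m$ such that
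\[ \|(\widehat U_\alpha-\kappa b_\alpha)_{\alpha\leq r}\|_c\leq\eps. \]
\end{prop}

\begin{proof}
We first reduce to the case where both sums equal $1$. Put $C=1-\sum b_\alpha^*b_\alpha$ and $C'=1-\sum b_\alpha b_\alpha^*$. In $\mathcal B\otimes B(\ell^2(\mathbb Z))$, take the elements $b_\alpha\otimes e_{00}$ together with
\begin{gather*}
C^{1/2}\otimes\sum_{s\geq0}e_{s+1,s},\qquad C'^{1/2}\otimes\sum_{s<0}e_{s+1,s},\\
(1-C)^{1/2}\otimes\sum_{s>0}e_{ss}+(1-C')^{1/2}\otimes\sum_{s<0}e_{ss}.
\end{gather*}
For this family both sums equal $1$. A contraction $U$ which works for it, compressed by $e_{00}$, works for the original family.

Assume now that both sums equal $1$, and put $X=\sum_\alpha b_\alpha\otimes\Gamma_\alpha$. Let
\[ d\mu(t)=\frac1{2\pi}\sqrt{\frac{4-t}{t}}\,dt\quad\text{on }[0,4]. \]
The moments of $\mu$ are the Catalan numbers $\mu_j$, and $\int\sqrt t\,d\mu=\kappa$. We claim that, for $j\geq1$ and $V_j=X(X^*X)^{j-1}$,
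\begin{equation}\label{eq:wick}
\|\E_m((X^*X)^j)-\mu_j1\|\leq\frac{j!}{m^2},\qquad\|\widehat{V_j}-\mu_jb\|_c\leq\frac{j!}{m^2}.
\end{equation}
This is a variant of the moment computations in \cite{HT,Bu}. By Wick's formula,
\[ \E\,\tau_m(\Gamma_{\alpha_1}^*\Gamma_{\alpha_2}\cdots\Gamma_{\alpha_{2j-1}}^*\Gamma_{\alpha_{2j}})=\sum_\pi m^{-2g(\pi)}, \]
where $\pi$ runs over those pairings of odd with even positions for which paired indices agree. Here $g(\pi)$ is a nonnegative integer, which vanishes exactly when $\pi$ is noncrossing. Of the $j!$ pairings, $\mu_j$ are noncrossing. The coefficient of $m^{-2g(\pi)}$ in $\E_m((X^*X)^j)$ is the sum of the words $b_{\alpha_1}^*b_{\alpha_2}\cdots b_{\alpha_{2j}}$ over indices which agree along $\pi$. In the $\alpha$-th entry of $\widehat{V_j}$ it is the analogous sum of words $b_{\alpha_1}b_{\alpha_2}^*\cdots b_{\alpha_{2j-1}}$, with $\alpha_{2j}=\alpha$ held fixed.

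For noncrossing $\pi$, summing successively over adjacent pairs reduces these coefficients to $1$ and $b_\alpha$, respectively. For arbitrary $\pi$, represent $\mathcal B$ on a Hilbert space and read the word from right to left. Let $b_\beta^\#$ denote $b_\beta$ or $b_\beta^*$, according to the position. When an index first occurs, apply the isometry $\zeta\mapsto\sum_\beta e_\beta\otimes b_\beta^\#\zeta$, which creates a new tensor factor $\C^r$. When it occurs again, apply to that factor the coisometry $e_\beta\otimes\zeta\mapsto b_\beta^\#\zeta$. This writes the first coefficient, and the column formed by the second, as products of contractions. So \eqref{eq:wick} holds.

Choose $\gamma>0$ so that $f(t)=(t+\gamma)^{-1/2}$ satisfies $|\int tf\,d\mu-\kappa|<\eps/4$, and let $U=Xf(X^*X)$. This is a contraction. Choose a real polynomial $p$ such that $h(t)=t(f(t)-p(t))^2$ satisfies $\int h\,d\mu<\eps^2/16$. Then $|\int t(f-p)\,d\mu|<\eps/4$. There is a polynomial $q\geq h$ on $[0,\infty)$ with $\int q\,d\mu<\eps^2/16$: approximate $h$ from above on $[0,6]$, and add a high power of $t/5$. Put $V=Xp(X^*X)$. By \eqref{eq:bessel} and \eqref{eq:wick},
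\begin{gather*}
\|\widehat U-\widehat V\|_c^2\leq\|\E_m(h(X^*X))\|\leq\|\E_m(q(X^*X))\|\leq\eps^2/16,\\
\Big\|\widehat V-\Big(\int tp\,d\mu\Big)b\Big\|_c\leq\eps/4,
\end{gather*}
once $m$ exceeds a bound which depends only on $\eps$, $p$ and $q$. The triangle inequality finishes the proof.
\end{proof}

The second estimate will show that $\kappa$ cannot be improved. Let $c_1,\ldots,c_d$ be a free circular family, with $\tau(c_i^*c_i)=1$, in a tracial von Neumann algebra $(\mathcal M,\tau)$.

\begin{prop}\label{prop:L1}
Let $N$ be a von Neumann algebra with a normal faithful finite trace $\sigma$. For all $y_1,\ldots,y_d\in N$ and all positive invertible $A,B\in N$,
\[ \Big\|\sum_ic_i\otimes y_i\Big\|_1\leq\frac\kappa2\sum_i\|A^{-1/4}y_iB^{-1/4}\|_2^2+\frac\kappa4\,\sigma(A+B). \]
In particular, if $\sigma$ is a state, then $\|\sum_ic_i\otimes y_i\|_1\leq\kappa(\sum_i\|y_i\|_2^2)^{1/2}$.
\end{prop}

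\begin{proof}
The second assertion follows from the first by optimizing over scalars $A=B$. Let $Y=\sum_ic_i\otimes y_i$. Since $\int_0^\infty\log(1+x^2/t^2)\,dt=\pi|x|$, we have
\[ \pi\|Y\|_1=\int_0^\infty F(t)\,dt,\qquad F(t)=(\tau\otimes\sigma)\log(1+t^{-2}Y^*Y). \]
Consider the positive invertible elements
\[ G_t=(\tau\otimes\id)\big(t(t^2+YY^*)^{-1}\big),\qquad H_t=(\tau\otimes\id)\big(t(t^2+Y^*Y)^{-1}\big) \]
of $N$. The matrix $\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$ is an $M_2(N)$-valued semicircular element, and its Cauchy transform at $it$ is $-i\,\mathrm{diag}(G_t,H_t)$. The equation $(z-\eta(\mathcal G(z)))\mathcal G(z)=1$ for the Cauchy transform $\mathcal G$ of a semicircular element with covariance $\eta$ (see \cite{HRS}) therefore reads
\begin{equation}\label{eq:dyson}
G_t^{-1}=t+\sum_iy_iH_ty_i^*,\qquad H_t^{-1}=t+\sum_iy_i^*G_ty_i.
\end{equation}

Put $\varphi(x)=x-1-\log x$. For positive invertible $G,H\in N$, define
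\[ J_t(G,H)=\sum_i\sigma(Gy_iHy_i^*)+\sigma(\varphi(tG))+\sigma(\varphi(tH)). \]
We claim that $F(t)=\min J_t$. The equations \eqref{eq:dyson} say that $(G_t,H_t)$ is a critical point of $J_t$. Any other pair is joined to it by a path
\[ G(s)=G_t^{1/2}e^{sZ}G_t^{1/2},\qquad H(s)=H_t^{1/2}e^{sZ'}H_t^{1/2}, \]
with $Z,Z'$ self-adjoint. Along this path, $\sigma(\log G(s))$ and $\sigma(\log H(s))$ are affine in $s$, while $\sigma(G(s))$ and $\sigma(H(s))$ are convex. With $w_i=G_t^{1/2}y_iH_t^{1/2}$,
\[ \sigma(G(s)y_iH(s)y_i^*)=\langle e^{sZ}w_ie^{sZ'},w_i\rangle_{L^2(N)}. \]
This is convex in $s$, by the spectral theorem for the self-adjoint operator $w\mapsto Zw+wZ'$. Hence the critical point is a minimum. Using criticality again, and the equality $\sigma(G_t)=\sigma(H_t)$, we obtain
\[ \frac{d}{dt}J_t(G_t,H_t)=\sigma(G_t-t^{-1})+\sigma(H_t-t^{-1})=F'(t). \]
Both $J_t(G_t,H_t)$ and $F(t)$ tend to $0$ as $t\to\infty$, which proves the claim.

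Let $g(s)\in(0,1)$ solve $s=g^{-1}-g$ for $s>0$, so that $sg=1-g^2$. Changing variables, and integrating by parts in the second integral, we find
\[ \int_0^\infty g(s)^2ds=\int_0^1(1+g^2)\,dg=\frac43,\qquad\int_0^\infty\varphi(sg(s))\,ds=\int_0^12g^2\,dg=\frac23. \]
Put $g_t(\alpha)=\alpha^{-1}g(t/\alpha)$. By scaling and the Cauchy--Schwarz inequality,
\[ \int_0^\infty g_t(\alpha)g_t(\beta)\,dt\leq\frac43(\alpha\beta)^{-1/2},\qquad\int_0^\infty\varphi(tg_t(\alpha))\,dt=\frac23\alpha. \]
Now integrate the inequality $F(t)\leq J_t(g_t(A),g_t(B))$ over $t$. We use the joint spectral measure, at the vector $y_i\in L^2(N)$, of left multiplication by $A$ and right multiplication by $B$. The result is
\[ \pi\|Y\|_1\leq\frac43\sum_i\|A^{-1/4}y_iB^{-1/4}\|_2^2+\frac23\,\sigma(A+B).\qedhere \]
\end{proof}

\section{On the largest Birkhoff defect}

Put $\Delta=2(1-\kappa^2)=2-128/(9\pi^2)$.

\begin{theorem}\label{th:defect}
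\leavevmode
\begin{enumerate}
\item[(1)] Every channel $T$ satisfies $\delta(T)\leq1$. For every $\eps>0$ there is a channel $T$ with $\delta(T^{\otimes k})\geq1-\eps$ for all $k\geq1$.
\item[(2)] Every $T\in\UCPT(n)$ satisfies $d_{\cb}(T,\F(n))\leq\Delta$. If $T$ has full Kraus rank, then $\limsup_k\delta(T^{\otimes k})\leq\Delta$.
\item[(3)] For every $\eps>0$ there are $n$ and $T\in\UCPT(n)$ of full Kraus rank such that
\[ \delta(T^{\otimes k})\geq d_{\cb}(T,\FM(n))\geq\Delta-\eps,\qquad k\geq1. \]
\end{enumerate}
\end{theorem}

Part (1) rests on the sharp Khintchine inequality of \cite{HM07} and on an example of U.~Haagerup and T.~Itoh \cite{HI}. Parts (2) and (3) use Section 4. We need two lemmas. The second is a test on a maximally entangled state, similar to the one in \cite{YDX}.

\begin{lemma}\label{lem:dom}
If $U$ is a random contraction in $M_n\otimes M_m$, then there is $\Phi\in\F_m(n)$ with $\sum_{\alpha\leq r}\widehat U_\alpha^*(\cdot)\widehat U_\alpha\lecp\Phi$.
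\end{lemma}

\begin{proof}
Every contraction $v$ is the average of two unitaries $u_1,u_2$. With $w=(u_1-u_2)/2$, we have $v^*zv+w^*zw=(u_1^*zu_1+u_2^*zu_2)/2$. So $x\mapsto(\id\otimes\tau_m)(v^*(x\otimes1)v)$ is dominated by an element of $\F_m(n)$. The completely positive maps dominated by elements of $\F_m(n)$ form a compact convex set. Take expectations and use \eqref{eq:bessel}.
\end{proof}

\begin{lemma}\label{lem:test}
Let $P\in M_n$ be a projection of rank $l$, and identify $PM_nP$ with $M_l$. Let $\Pi$ be the orthogonal projection of $L^2(M_l,\tau_l)$ onto a subspace $K$. There is a linear functional $\ell$ on the space of linear maps on $M_n$ such that
\[ \ell\Big(\sum_jb_j^*(\cdot)b_j\Big)=\sum_j\|\Pi(Pb_jP)\|_2^2, \]
and $\|T-\Phi\|_{\cb}\geq2(\ell(T)-\ell(\Phi))$ for all $T,\Phi\in\UCPT(n)$. If $P=1$, then $\ell(\Phi_u)=\|(\Pi\otimes\id)u\|_2^2$.
\end{lemma}

\begin{proof}
Let $e_1,\ldots,e_l$ be an orthonormal basis of $P\C^n$, and let $\Omega=l^{-1/2}\sum_se_s\otimes e_s$. Let $Q$ be the projection of $\C^n\otimes P\C^n$ onto $(K\otimes1)\Omega$. Define $\ell(\Psi)=\langle(\Psi\otimes\id)(Q)\Omega,\Omega\rangle$. The first formula is immediate. The inequality follows by applying $(T-\Phi)\otimes\id$ to the symmetry $2Q-1$. For the last formula, write $u=\sum_jb_j\otimes v_j$ with the $v_j$ orthonormal in $L^2(N)$. Then $\Phi_u=\sum_jb_j^*(\cdot)b_j$.
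\end{proof}

\begin{proof}[Proof of Theorem \ref{th:defect}]
(1) Write $T=\sum_ia_i^*(\cdot)a_i$, so that $\sum a_i^*a_i=\sum a_ia_i^*=1$. By \cite[Theorem 1.1]{HM07}, for independent standard complex Gaussians $\gamma_i$ and $y_i\in M_n$,
\[ \sqrt2\;\E\,\Tr\Big|\sum_i\gamma_iy_i\Big|\geq\inf_{y_i=v_i+w_i}\Big\{\Tr\Big(\sum_iv_i^*v_i\Big)^{1/2}+\Tr\Big(\sum_iw_iw_i^*\Big)^{1/2}\Big\}. \]
The right-hand side is at least $|\sum_i\Tr(a_i^*y_i)|$. By the Hahn--Banach theorem, there is a random contraction $U\in M_n$ with $\E(U\bar\gamma_i)=a_i/\sqrt2$. Lemma \ref{lem:dom}, with $m=1$, gives $\Phi\in\MU(n)$ with $\frac12T\lecp\Phi$. Thus $\Phi=\frac12(T+T')$ for a channel $T'$, and $\|T-\Phi\|_{\cb}\leq1$.

For the lower bound, let $p\geq1$ and $l=\binom{2p+1}{p}$. Identify both $\Lambda^p\C^{2p+1}$ and $\Lambda^{p+1}\C^{2p+1}$ with $\C^l$. As in \cite{HI}, the operators $a_i\zeta=(p+1)^{-1/2}e_i\wedge\zeta$, $1\leq i\leq2p+1$, satisfy $\sum a_i^*a_i=\sum a_ia_i^*=1$. Every nonzero element $b$ of their span $K$ has rank $\binom{2p}{p}=\rho l$, where $\rho=\frac{p+1}{2p+1}$. So $\|b\|_1\leq\sqrt\rho\,\|b\|_2$, and by duality $\|\Pi v\|_2^2\leq\rho$ for every contraction $v\in M_l$.

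Let $T$ be the channel on $M_{l+1}$ with Kraus operators $a_i\oplus0$ and $e=0\oplus1$. Apply Lemma \ref{lem:test} to $T^{\otimes k}$, with $P=(1-e)\otimes e^{\otimes(k-1)}$. Then $\ell(T^{\otimes k})=\sum_i\|a_i\|_2^2=1$, while $\ell\leq\rho$ on the mixed unitary channels. Hence $\delta(T^{\otimes k})\geq2(1-\rho)=2p/(2p+1)$ for all $k$.

(2) Let $\eps>0$, and fix $m\geq m_0$ as in Proposition \ref{prop:round}. Apply that proposition to the Kraus operators of $T$, and put $T'=\sum_\alpha\widehat U_\alpha^*(\cdot)\widehat U_\alpha$. Since $\|\widehat U\|_c\leq1$, we have $\|T'-\kappa^2T\|_{\cb}\leq2\eps$. Lemma \ref{lem:dom} gives $\Phi\in\F_m(n)$ with $T'\lecp\Phi$, so that
\[ \|\Phi-T'\|_{\cb}=\|1-T'(1)\|\leq1-\kappa^2+2\eps. \]
Consequently
\begin{equation}\label{eq:uniform}
d_{\cb}(T,\F_m(n))\leq\Delta+4\eps\qquad\text{for all }n\text{ and all }T\in\UCPT(n).
\end{equation}
This proves the first assertion. Since $m$ does not depend on $n$, \eqref{eq:uniform} holds for all tensor powers of $T$ at once. If $T$ has full Kraus rank, apply both parts of Lemma \ref{lem:noise} with noise parameter $k^{-3/4}$. This gives $\limsup_k\delta(T^{\otimes k})\leq\Delta+4\eps$.

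(3) Fix $d$. Almost surely, $d$ independent normalized Gaussian $n\times n$ matrices converge in $*$-moments to $c_1,\ldots,c_d$ as $n\to\infty$ (see \cite{HP}), and their row and column norms converge to $1+\sqrt d$ \cite{Ge}. Fix such a sequence $z_i=z_i^{(n)}\in M_n$, and put $a_i=z_i/(2+\sqrt d)$. For large $n$, the matrices $C=1-\sum a_i^*a_i$ and $C'=1-\sum a_ia_i^*$ are positive and invertible, and they have the same trace. Hence
\[ T_n(x)=\sum_ia_i^*xa_i+\frac{\Tr(C'x)}{\Tr(C')}\,C \]
is a channel of full Kraus rank. Apply Lemma \ref{lem:test} with $P=1$ and $K=\mathrm{span}\{z_i\}$. Then
\[ \ell(T_n)\geq\sum_i\|a_i\|_2^2=\frac{d}{(2+\sqrt d)^2}+o(1). \]

Let $u\in M_n\otimes N$ be any unitary. In what follows, all $o(1)$ terms are uniform in $N$ and $u$. Put
\[ v_i=(\tau_n\otimes\id)((z_i^*\otimes1)u),\qquad\theta=\sum_i\|v_i\|_2^2,\qquad Y=\sum_iz_i\otimes v_i. \]
The norms $\|v_i\|\leq\|z_i\|$ are bounded in terms of $d$ alone. The Gram matrix of the $z_i$ tends to the identity, so $\ell(\Phi_u)=\theta+o(1)$. Each $*$-moment of $Y$ differs by $o(1)$ from the corresponding $*$-moment of $\sum_ic_i\otimes v_i$, and both operators are uniformly bounded. Approximating the square root by polynomials and using Proposition \ref{prop:L1}, we obtain
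\[ \theta=(\tau_n\otimes\tau_N)(Y^*u)\leq\|Y\|_1=\Big\|\sum_ic_i\otimes v_i\Big\|_1+o(1)\leq\kappa\sqrt\theta+o(1). \]
Thus $\ell\leq\kappa^2+o(1)$ on $\FM(n)$, and
\[ \liminf_{n\to\infty}d_{\cb}(T_n,\FM(n))\geq2\Big(\frac{d}{(2+\sqrt d)^2}-\kappa^2\Big). \]
The right-hand side tends to $\Delta$ as $d\to\infty$. The remaining inequality in (3) follows from Lemma \ref{lem:basic}(d).
\end{proof}

\begin{rem}\label{rem:open}
The channels showing optimality have growing dimension. We do not know whether a single channel of full Kraus rank satisfies $\delta(T^{\otimes k})\to\Delta$. Nor do we know whether $\liminf_k\delta(T^{\otimes k})$ can be arbitrarily small for non-factorizable $T$.
\end{rem}

\section{On the best constant in the noncommutative little Grothendieck inequality}

Let $OH(I)$ be Pisier's operator Hilbert space, with orthonormal basis $(e_j)_{j\in I}$. For $u_j\in M_D$ one has (see \cite{Pi})
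\begin{equation}\label{eq:OH}
\Big\|\sum_je_j\otimes u_j\Big\|^2=\Big\|\sum_ju_j\otimes\bar u_j\Big\|=\sup_{\xi,\eta}\sum_j\|\eta^{1/2}u_j\xi^{1/2}\|_2^2.
\end{equation}
Here $\|\cdot\|_2$ is the Hilbert--Schmidt norm, and $\xi,\eta$ range over positive invertible matrices with $\|\xi\|_2=\|\eta\|_2=1$.

\begin{theorem}\label{th:GT}
For every C$^*$-algebra $\mathcal A$ and every completely bounded map $T\colon\mathcal A\to OH(I)$, there are states $f_1,f_2$ on $\mathcal A$ such that
\[ \|Tx\|\leq\frac{3\pi}{8}\,\|T\|_{\cb}\,f_1(xx^*)^{1/4}f_2(x^*x)^{1/4},\qquad x\in\mathcal A. \]
The constant $3\pi/8$ is the best possible.
\end{theorem}

The inequality follows from the next lemma. Its proof combines Proposition \ref{prop:round} with the embezzlement weights used by O.~Regev and T.~Vidick \cite{RV}.

\begin{lemma}\label{lem:GT}
For all finite families $x_i\in\mathcal A$ and $\lambda_i>0$,
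\[ \kappa^2\sum_i\|Tx_i\|^2\leq\|T\|_{\cb}^2\,\Big\|\sum_i\lambda_ix_i^*x_i\Big\|^{1/2}\Big\|\sum_i\lambda_i^{-1}x_ix_i^*\Big\|^{1/2}. \]
\end{lemma}

\begin{proof}
Passing to the bidual, we may assume that $\mathcal A$ is unital. We may also assume that $I$ is finite and, after rescaling the $x_i$ and the $\lambda_i$, that both norms on the right equal $1$. For $1\leq p,q\leq D$, let
\[ w_{pq}(\lambda)=\lambda^{-1}\,\big|(p-1,p]\cap(\lambda^2(q-1),\lambda^2q]\big|. \]
Then $\sum_pw_{pq}(\lambda)\leq\lambda$ and $\sum_qw_{pq}(\lambda)\leq\lambda^{-1}$. For fixed $\lambda$, as $D\to\infty$,
\begin{equation}\label{eq:emb}
\sum_{p,q}\frac{w_{pq}(\lambda)}{\sqrt{pq}}=\frac1\lambda\int_0^{D\min(1,\lambda^2)}\frac{ds}{\sqrt{\lceil s\rceil\lceil s/\lambda^2\rceil}}=\log D+O(1).
\end{equation}
The elements $b_{ipq}=w_{pq}(\lambda_i)^{1/2}x_i\otimes e_{pq}$ of $\mathcal A\otimes M_D$ satisfy the hypothesis of Proposition \ref{prop:round}. Let $U\in\mathcal A\otimes M_D\otimes M_m$ be the random contraction which it provides. Let $T_j$ be the coordinates of $T$, and let $\xi\in M_D$ be the diagonal matrix with entries $(h_Dp)^{-1/2}$, where $h_D=\sum_{p\leq D}1/p$.

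Apply \eqref{eq:OH} to $(T\otimes\id)(U)$, with both weights equal to $\xi\otimes m^{-1/2}1$. Taking expectations and using Bessel's inequality for the orthonormal family $(\Gamma_\alpha)$, we get
\[ \|T\|_{\cb}^2\geq\sum_{i,p,q}\sum_j\big\|\xi^{1/2}(T_j\otimes\id)(\widehat U_{ipq})\,\xi^{1/2}\big\|_2^2. \]
For fixed $D$, letting $m\to\infty$ allows us to arrange that $\widehat U_{ipq}\to\kappa b_{ipq}$ in norm. Therefore
\[ \|T\|_{\cb}^2\geq\kappa^2\sum_i\|Tx_i\|^2\,\frac1{h_D}\sum_{p,q}\frac{w_{pq}(\lambda_i)}{\sqrt{pq}}. \]
Let $D\to\infty$ and use \eqref{eq:emb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:GT}]
On pairs $(f_1,f_2)$ of positive functionals of norm at most $1$, consider the functions
\[ \frac12\|T\|_{\cb}^2\sum_i\big(\lambda_i^{-1}f_1(x_ix_i^*)+\lambda_if_2(x_i^*x_i)\big)-\kappa^2\sum_i\|Tx_i\|^2. \]
They form a convex cone of affine weak$^*$-continuous functions on a compact convex set. By Lemma \ref{lem:GT}, each of them has a nonnegative maximum. By the minimax theorem, there is a pair $(f_1,f_2)$ at which all of them are nonnegative, and we may enlarge $f_1$ and $f_2$ to states. Taking a single $x$ and optimizing over $\lambda$ gives the stated inequality.

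To prove optimality, define $T\colon\mathcal M\to OH(\{1,\ldots,d\})$ by $Tx=\sum_i\tau(c_i^*x)e_i$. We show that $\|T\|_{\cb}\leq\kappa$. Let $U\in\mathcal M\otimes M_D$ be a contraction, let $u_i=(\tau\otimes\id)((c_i^*\otimes1)U)$, and let $\xi,\eta$ be as in \eqref{eq:OH}. Put
\[ \theta=\sum_i\|\eta^{1/2}u_i\xi^{1/2}\|_2^2,\qquad Y=\sum_ic_i\otimes\eta u_i\xi. \]
Proposition \ref{prop:L1}, with $\sigma=\Tr$, $A=\kappa\eta^2$ and $B=\kappa\xi^2$, gives
\[ \theta=(\tau\otimes\Tr)(Y^*U)\leq\|Y\|_1\leq\frac\theta2+\frac{\kappa^2}2. \]
So $\theta\leq\kappa^2$, as required.

Suppose now that $\|Tx\|\leq Cf_1(xx^*)^{1/4}f_2(x^*x)^{1/4}$ for some states $f_1,f_2$ and all $x\in\mathcal M$. In the Fock space model, $c_i=l_i+(l_i')^*$, where the $2d$ operators $l_i,l_i'$ are isometries with orthogonal ranges. Hence $\|\sum c_i^*c_i\|$ and $\|\sum c_ic_i^*\|$ are at most $(1+\sqrt d)^2$. Since $Tc_i=e_i$, the Cauchy--Schwarz inequality yields
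\[ d=\sum_i\|Tc_i\|^2\leq C^2(1+\sqrt d)^2. \]
Thus $C/\|T\|_{\cb}\geq\kappa^{-1}\sqrt d/(1+\sqrt d)$, which tends to $3\pi/8$ as $d\to\infty$.
\end{proof}

\end{document}
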